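\documentclass[12pt]{article}
\usepackage{amsmath,amsfonts,amssymb,latexsym}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newenvironment{proof}[1][Proof]{\noindent\textbf{#1.} }{\hfill$\Box$\bigskip}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Many $r$-cliques force complete $r$-partite subgraphs of optimal order}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $r\geq2$, $C=10^{6}r^{5}$, $0<c\leq1/r!$, $0<\eps\leq1$, and $\eps\ln n\geq C\ln^{2}(1/c)$. We show that $cn^{r}$ cliques of order $r$ in an $n$-vertex graph force a complete $r$-partite subgraph in which all parts have at least $\eps\ln n/(C\ln(1/c))$ vertices and one part has more than $n^{1-\eps}$ vertices. This is best possible up to the value of $C$. For $r\geq3$, the best coefficient of $\ln n$ known before was $c^{1/2+o(1)}$. The result extends to blowups of all graphs and proves a Ramsey-type conjecture of Gir\~{a}o, Hunter, and Wigderson.
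\end{abstract}

\subsection*{Main results}

This note determines the order of magnitude of the constant in Nikiforov's theorem on graphs with many cliques.

That theorem \cite{Nik08} says that if $c^{r}\ln n\geq1$, then $cn^{r}$ cliques of order $r$ in an $n$-vertex graph force a complete $r$-partite subgraph whose first $r-1$ parts have size $\lfloor c^{r}\ln n\rfloor$ and whose last part is larger than $n^{1-c^{r-1}}$. In \cite{Nik08a} it was extended from cliques to arbitrary graphs.

For a graph $H$ of order $r$ with at least one edge, let $a_{H}(c)$ be the supremum of all $a$ such that, for large $n$, any $cn^{r}$ copies of $H$ in an $n$-vertex graph force a blowup of $H$ with parts of size at least $a\ln n$. As $c\to0$, random graphs give $a_{H}(c)=O_{H}(1/\ln(1/c))$. The lower bound was raised to $c^{1+o(1)}$ by R\"{o}dl and Schacht \cite{RoSc12}, to $c^{1-1/e(H)+o(1)}$ by Fox, Luo, and Wigderson \cite{FLW21}, and recently to $\Omega_{H}(\sqrt{c}/\ln^{2}(1/c))$ by Fox, Wigderson, and Zhou \cite{FWZ26}. Mubayi \cite{Mub26} proved the analog for hypergraphs; for graphs his bound is linear in $c$. Gir\~{a}o, Hunter, and Wigderson \cite{GHW25} showed that random graphs give the right order when $H$ is triangle-free, and conjectured that they always do. No graph containing a triangle was known to have this property.

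We prove that
\[
a_{H}(c)=\Theta_{H}\left(\frac{1}{\ln(1/c)}\right)
\]
for every $H$ with an edge. Moreover, the bound stays valid when $c$ decreases with $n$, down to $c=\exp(-\sqrt{(\ln n)/C})$, and it comes with the right trade-off between the small parts and the large one.

We use the notation of \cite{Nik08}. The complete $r$-partite graph with part sizes $s_{1},\ldots,s_{r}$ is $K_{r}(s_{1},\ldots,s_{r})$. A set $M$ of $r$-cliques \emph{covers} such a subgraph if each edge of the subgraph lies in a member of $M$, and the subgraph contains $\min_{i}s_{i}$ disjoint members of $M$. We write $[r]=\{1,\ldots,r\}$ and $y_{+}=\max\{y,0\}$, and throughout we set
\[
C=10^{6}r^{5}.
\]

Our main result is the following.

\begin{theorem}
\label{th1}Let $r\geq2$, $0<c\leq1/r!$, $0<\eps\leq1$, and $\eps\ln n\geq C\ln^{2}(1/c)$. If $M$ is a set of $r$-cliques in a graph of order $n$ and $|M|\geq cn^{r}$, then $M$ covers a $K_{r}(s,\ldots,s,t)$ with
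\[
s=\left\lceil\frac{\eps\ln n}{C\ln(1/c)}\right\rceil,\qquad t\geq s,\qquad t>n^{1-\eps}.
\]
\end{theorem}

The condition $c\leq1/r!$ is no restriction, since $|M|\leq\binom{n}{r}$. We shall prove a more general statement about $r$-tuples.

\begin{theorem}
\label{th2}Let $r,c,\eps,n,s$ be as in Theorem \ref{th1}. Let $|V|=n$, and let $N\subset V^{r}$ satisfy $|N|\geq cn^{r}$. Then there are sets $S_{1},\ldots,S_{r}\subset V$ with $|S_{1}|=\cdots=|S_{r-1}|=s$ and $|S_{r}|>n^{1-\eps}$ such that:

(a) whenever $i\neq j$, $u\in S_{i}$, and $v\in S_{j}$, some $y\in N$ has $y_{i}=u$ and $y_{j}=v$;

(b) $S_{1}\times\cdots\times S_{r}$ contains $s$ members of $N$, any two of which differ in every coordinate.
\end{theorem}

\subsubsection*{Remarks}

\begin{itemize}
\item[-] Theorem \ref{th1} is tight up to a factor depending only on $r$. Fix $c\leq(2\cdot r!)^{-2}$ and $\eps<1$, and take a random graph with edge probability $\rho=c^{1/(r(r-1))}$. With probability tending to $1$ it has $(1+o(1))\sqrt{c}\,n^{r}/r!>cn^{r}$ cliques of order $r$. For $s=\lceil r^{2}\eps\ln n/\ln(1/c)\rceil$ and $t=\lceil n^{1-\eps}\rceil$, its expected number of subgraphs $K_{2}(s,t)$ is at most
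\[
n^{s}(en\rho^{s}/t)^{t}\leq n^{s}\left(en^{-\eps/(r-1)}\right)^{t}=o(1).
\]

\item[-] If $c$ is so small that $Cc\ln^{2}(1/c)\leq1$, the main theorem of \cite{Nik08} follows from the case $\eps=c^{r-1}$. Indeed, $c^{r}\ln n\geq1$ then gives $\eps\ln n\geq1/c\geq C\ln^{2}(1/c)$, and $s\geq c^{r}\ln n$. For the same bound on $t$, we gain a factor $1/(Cc\ln(1/c))$ in $s$.

\item[-] Let $H$ be any graph on $[r]$, and apply Theorem \ref{th2} to the set of embeddings of $H$ in a graph $G$. By (a), the sets $S_{i}$ are disjoint and span a blowup of $H$. Hence $a_{H}(c)\geq1/(C\ln(1/c))$ for $c\leq1/r!$. If we start with $cn^{r}$ induced embeddings, then in addition $G$ has no edges between $S_{i}$ and $S_{j}$ whenever $ij$ is a nonedge of $H$.

\item[-] Let $q,r\geq2$ and $s\geq s_{0}=100^{r}q^{4r^{2}}$. Then every $q$-coloring of the edges of the complete graph of order $q^{(Cr^{2}+1)s}$ contains a monochromatic $K_{r}(s,\ldots,s)$. The case $r=3$ proves Conjecture 1.6 of \cite{GHW25}.

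The deduction is the one used in \cite{GHW25} for triangle-free graphs. Lemma 4.1 there states that every $q$-coloring of a complete graph of order $m\geq q^{s_{0}}$ has disjoint vertex sets $V_{1},\ldots,V_{r}$, each of size at least $q^{-s_{0}}m$, and a color in which at least $(2q)^{-\binom{r}{2}}\prod_{i}|V_{i}|$ of their transversals are cliques. Take $m=q^{(Cr^{2}+1)s}$. By averaging, we may shrink each $V_{i}$ to size $n=q^{Cr^{2}s}$ without lowering this density. Now identify each $V_{i}$ with $[n]$ and apply Theorem \ref{th2} with $c=q^{-r^{2}}$ and $\eps=1$.\bigskip
\end{itemize}

We derive Theorem \ref{th2} from four lemmas. The plan of growing the subgraph greedily, re-optimizing a potential after each step, is due to Fox, Wigderson, and Zhou \cite{FWZ26}. Our potential is a weighted relative of their energy, and a partite form of the $p$-spectral radius studied in \cite{KLM14}. The idea of working with the two-dimensional marginals of an optimized set of tuples appears in the work of Kelley, Lovett, and Meka \cite{KLM23}. The decoupling and positivity arguments behind (\ref{dec}) below are also taken from \cite{KLM23} and from Kelley and Meka \cite{KeMe23}; see \cite{FHHK23} for a related counting lemma. The main new point is Lemma \ref{step}, which shows that a greedy step costs only a fixed power of $c$.

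All probability spaces below are finite. We write $\nu(g)$ for the mean of a function $g$ under a probability measure $\nu$, and $\|Y\|_{m}=(\E|Y|^{m})^{1/m}$ for a random variable $Y$.

\begin{lemma}
\label{conc}Let $q,\ell,\kappa$ be positive integers and $b$ be a real number with $\ell\geq q$, $b\geq4\ell$, and $\kappa\geq4q^{2}b$. Let $g_{1},\ldots,g_{q}$ be independent random nonnegative functions on a probability space with measure $\nu$, such that always $\nu(g_{i})=1$. Let $(g_{1}',\ldots,g_{q}')$ be an independent copy of $(g_{1},\ldots,g_{q})$, and set $Y_{I}=\nu\left(\prod_{i\in I}g_{i}g_{i}'\right)$. If $\E Y_{I}^{\kappa}\leq e^{b|I|^{2}}$ for every nonempty $I\subset[q]$, then
\[
\|\nu(g_{1}\cdots g_{q})-1\|_{2\ell}\leq5q^{2}b/\kappa.
\]
\end{lemma}

\begin{proof}
Set $\delta=3b/\kappa$. We first bound the upper tail of $Y_{I}$. Write $Y_{I}=\beta Z$ with $\beta=e^{b|I|^{2}/\kappa}$, so that $\E Z^{\kappa}\leq1$. The binomial theorem gives
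\[
\left(\frac{\kappa}{4\ell}\right)^{4\ell}(Z-1)_{+}^{4\ell}\leq\binom{\kappa}{4\ell}(Z-1)_{+}^{4\ell}\leq Z^{\kappa},
\]
and so $\|(Z-1)_{+}\|_{4\ell}\leq4\ell/\kappa$. As $2b|I|^{2}/\kappa\leq1/2$, we get
\begin{equation}
\|(Y_{I}-1)_{+}\|_{4\ell}\leq\beta(1+4\ell/\kappa)-1\leq e^{2b|I|^{2}/\kappa}-1\leq|I|^{2}\delta.\label{up}
\end{equation}

Next, let $\varphi,\psi$ be independent random real functions, with independent copies $\varphi',\psi'$. For each positive integer $m$, expanding the power gives
\[
\E\left[\nu(\varphi\psi)^{m}\right]=\left\langle\E\varphi^{\otimes m},\E\psi^{\otimes m}\right\rangle,
\]
where $\varphi^{\otimes m}(u_{1},\ldots,u_{m})=\varphi(u_{1})\cdots\varphi(u_{m})$ and the inner product is that of $L^{2}(\nu^{m})$. In particular, the $m$th moment of $W=\nu(\varphi\varphi')$ is the squared norm of $\E\varphi^{\otimes m}$, so all moments of $W$ are nonnegative. Now let $m$ be even. By the Cauchy--Schwarz inequality,
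\[
\|\nu(\varphi\psi)\|_{m}^{2}\leq\|\nu(\varphi\varphi')\|_{m}\|\nu(\psi\psi')\|_{m}.
\]
Also, $\E W^{m+1}\geq0$ implies $\E|W|^{m+1}\leq2\E W_{+}^{m+1}$, and so $\|W\|_{m}\leq\sqrt{2}\,\|W_{+}\|_{m+1}$. The same holds for $\psi$; hence,
\begin{equation}
\|\nu(\varphi\psi)\|_{m}^{2}\leq2\,\|\nu(\varphi\varphi')_{+}\|_{m+1}\|\nu(\psi\psi')_{+}\|_{m+1}.\label{dec}
\end{equation}

For $j\in[q]$, set $P_{j}=\nu(g_{1}\cdots g_{j})$, $P_{j}'=\nu(g_{1}'\cdots g_{j}')$, and $m_{j}=2\ell+2(q-j)$. We show by induction on $j$ that
\begin{equation}
\|P_{j}-1\|_{m_{j}}\leq\tfrac{3}{2}j^{2}\delta.\label{ind}
\end{equation}
This holds for $j=1$ because $P_{1}=1$. Suppose it holds for some $j<q$, and let $\varphi=g_{1}\cdots g_{j}-1$ and $\psi=g_{j+1}-1$. Then
\begin{gather*}
\nu(\varphi\psi)=P_{j+1}-P_{j},\qquad\nu(\psi\psi')=Y_{\{j+1\}}-1,\\
\nu(\varphi\varphi')=(Y_{[j]}-1)-(P_{j}-1)-(P_{j}'-1).
\end{gather*}
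Since $m_{j+1}+1\leq m_{j}\leq4\ell$, inequalities (\ref{up}), (\ref{dec}), and (\ref{ind}) give
\[
\|P_{j+1}-P_{j}\|_{m_{j+1}}^{2}\leq2\left(j^{2}\delta+3j^{2}\delta\right)\delta\leq(3j\delta)^{2}.
\]
As $\frac{3}{2}j^{2}+3j\leq\frac{3}{2}(j+1)^{2}$, we obtain (\ref{ind}) for $j+1$. The case $j=q$ proves the lemma.
\end{proof}

We turn to the potential. Fix an integer $k\geq3$ and let $p=k/(k-1)$. For $N\subset V^{r}$, where $|V|=n$, define
\begin{equation}
\lambda(N)=\max\frac{1}{n^{r}}\sum_{x\in N}f_{1}(x_{1})\cdots f_{r}(x_{r}),\label{lam}
\end{equation}
the maximum being over all $f_{1},\ldots,f_{r}:V\to[0,\infty)$ with $\sum_{v}f_{i}(v)^{p}=n$ for each $i$.

\begin{lemma}
\label{basic}We have $\lambda(N)^{k}\leq|N|/n^{r}\leq\lambda(N)$. If $i\in[r]$, $v\in V$, and $N'=\{x\in N:x_{i}\neq v\}$, then $\lambda(N')^{k}\geq\lambda(N)^{k}-1/n$.
\end{lemma}

\begin{proof}
The first bound is H\"{o}lder's inequality, and the second follows by taking all $f_{i}=1$. For the last one, take optimal functions for $N$ and set $\theta=f_{i}(v)^{p}/n$. Splitting the sum in (\ref{lam}) and using H\"{o}lder's inequality again, we get
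\[
\lambda(N)\leq(1-\theta)^{1/p}\lambda(N')+\theta^{1/p}\lambda(N\setminus N')\leq\left(\lambda(N')^{k}+\lambda(N\setminus N')^{k}\right)^{1/k}.
\]
Finally, $\lambda(N\setminus N')^{k}\leq|N\setminus N'|/n^{r}\leq1/n$.
\end{proof}

The next two lemmas share the following setting. Let $\ell$ be a positive integer, let $\lambda=\lambda(N)\geq e^{-\ell}$, and let $f_{1},\ldots,f_{r}$ attain the maximum in (\ref{lam}). Write $X_{i}$ for the support of $f_{i}$, and define a probability measure on $X=X_{1}\times\cdots\times X_{r}$ by
\[
\mu(x)=\frac{1_{N}(x)f_{1}(x_{1})\cdots f_{r}(x_{r})}{\lambda n^{r}}.
\]
Since $f_{i}$ is optimal when the other functions are fixed, the equality case of H\"{o}lder's inequality gives
\[
\frac{1}{n^{r-1}}\sum_{x\in N,\,x_{i}=v}\ \prod_{j\neq i}f_{j}(x_{j})=\lambda f_{i}(v)^{p-1}.
\]
Thus the $i$th marginal of $\mu$ is $\mu_{i}(v)=f_{i}(v)^{p}/n$. Norms of functions on $X_{i}$ will be taken with respect to $\mu_{i}$. If $N'\subset N$ and $w_{i}\geq0$ are functions on $X_{i}$, then testing $\lambda(N')$ on the functions $f_{i}w_{i}$, suitably scaled, shows that
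\begin{equation}
\sum_{x\in N'\cap X}\mu(x)\prod_{i=1}^{r}w_{i}(x_{i})\leq\frac{\lambda(N')}{\lambda(N)}\prod_{i=1}^{r}\|w_{i}\|_{p}.\label{hyp}
\end{equation}

Let $\pi=\mu_{1}\times\cdots\times\mu_{r}$ and
\[
T(x)=\frac{\mu(x)}{\pi(x)}=\frac{1_{N}(x)}{\lambda}\prod_{i=1}^{r}f_{i}(x_{i})^{1-p}.
\]
As $k(p-1)=p$, we have
\begin{equation}
\pi(T^{k})=\lambda^{-k}|N\cap X|/n^{r}\leq e^{k\ell}.\label{Tk}
\end{equation}
Hence $\pi(T^{2})\leq e^{2\ell}$. By the Cauchy--Schwarz inequality, every set $U\subset X$ and every function $w\geq0$ on $X$ satisfy
\begin{equation}
\mu(U)\leq e^{\ell}\pi(U)^{1/2},\qquad\mu(w)\leq\mu(w^{\ell})^{1/\ell}\leq e\,\pi(w^{2\ell})^{1/(2\ell)}.\label{chg}
\end{equation}

For $i\neq j$, $u\in X_{i}$, and $v\in X_{j}$, set
\[
F_{ij}(u,v)=F_{ji}(v,u)=\frac{\mu(\{x:x_{i}=u,\ x_{j}=v\})}{\mu_{i}(u)\mu_{j}(v)}.
\]
This is the conditional mean of $T$ under $\pi$, given $x_{i}=u$ and $x_{j}=v$. Note that $\mu_{i}(F_{ij}(\cdot,v))=1$ for every $v\in X_{j}$.

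\begin{lemma}
\label{mom}Let $i\in[r]$ and $0\leq h\leq k/2$, and let $j_{1},\ldots,j_{h}\in[r]\setminus\{i\}$, repetitions allowed. Choose $v_{1},\ldots,v_{h}$ independently, $v_{d}$ with distribution $\mu_{j_{d}}$, and let $w_{h}=\prod_{d=1}^{h}F_{ij_{d}}(\cdot,v_{d})$. Then
\[
\E\|w_{h}\|_{p}^{k}\leq e^{h(h+1)\ell}.
\]
\end{lemma}

\begin{proof}
We use induction on $h$, starting with $w_{0}=1$. Let $h\geq1$ and $j=j_{h}$. Fix $v_{1},\ldots,v_{h-1}$, and define $\varphi(v)=\mu_{i}(w_{h-1}F_{ij}(\cdot,v))$ for $v\in X_{j}$. By (\ref{hyp}) with $N'=N$,
\[
\mu_{j}(\varphi^{k})=\sum_{x\in X}\mu(x)w_{h-1}(x_{i})\varphi(x_{j})^{k-1}\leq\|w_{h-1}\|_{p}\,\mu_{j}(\varphi^{k})^{1-1/k},
\]
so $\mu_{j}(\varphi^{k})\leq\|w_{h-1}\|_{p}^{k}$. Since $\varphi(v_{h})=\|w_{h}\|_{1}$, averaging over $v_{1},\ldots,v_{h-1}$ gives
\begin{equation}
\E\|w_{h}\|_{1}^{k}\leq\E\|w_{h-1}\|_{p}^{k}\leq e^{h(h-1)\ell}.\label{one}
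\end{equation}

Let $\tau(u)$ be the conditional mean of $T^{k}$ under $\pi$, given $x_{i}=u$. Jensen's inequality gives $\E[F_{ij_{d}}(u,v_{d})^{k}]\leq\tau(u)$, and so, by independence, $\E[w_{h}(u)^{k}]\leq\tau(u)^{h}$. Since $1/p=(1-2/k)+(2/k)/2$, H\"{o}lder's inequality gives $\|w_{h}\|_{p}^{k}\leq\|w_{h}\|_{1}^{k-2}\|w_{h}\|_{2}^{2}$. Applying it once more, we get
\[
\E\|w_{h}\|_{p}^{k}\leq\sum_{u\in X_{i}}\mu_{i}(u)\,\E\left[\|w_{h}\|_{1}^{k-2}w_{h}(u)^{2}\right]\leq\left(\E\|w_{h}\|_{1}^{k}\right)^{1-2/k}\mu_{i}(\tau^{2h/k}).
\]
By concavity and (\ref{Tk}), $\mu_{i}(\tau^{2h/k})\leq\pi(T^{k})^{2h/k}\leq e^{2h\ell}$. Together with (\ref{one}), this completes the induction.
\end{proof}

For $z\in N$, let $N(z)$ be the set of all $x\in N$ with the following property: for every ordered pair $i\neq j$, some $y\in N$ has $y_{i}=x_{i}$ and $y_{j}=z_{j}$. Set
\[
A=2\cdot10^{4}r^{5}=C/50.
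\]
It is essential that the loss in the next lemma does not depend on $k$.

\begin{lemma}
\label{step}Let $\ell\geq r\geq2$, let $k\geq2A\ell$ be a multiple of $r$, and let $\lambda(N)\geq e^{-\ell}$. Then some $z\in N$ satisfies
\[
\lambda(N(z))^{k}\geq e^{-A\ell}\lambda(N)^{k}.
\]
\end{lemma}

\begin{proof}
Set $\eta=\ell/k$, so that $r^{5}\eta\leq1/40000$. For $j\in[r]$ and $v\in X_{j}$, define a function $g_{j,v}$ on $X$ and its mean by
\[
g_{j,v}(x)=\prod_{i\neq j}F_{ij}(x_{i},v),\qquad\alpha_{j}(v)=\mu(g_{j,v}).
\]
Let $h\leq2r$ and $j_{1},\ldots,j_{h}\in[r]$, and choose $v_{1},\ldots,v_{h}$ independently, $v_{d}$ with distribution $\mu_{j_{d}}$. Then
\begin{equation}
\prod_{d=1}^{h}g_{j_{d},v_{d}}(x)=\prod_{i=1}^{r}w_{i}(x_{i}),\qquad\text{where }w_{i}=\prod_{d:\,j_{d}\neq i}F_{ij_{d}}(\cdot,v_{d}).\label{fac}
\end{equation}
Put $D=\prod_{i}\|w_{i}\|_{p}$. By (\ref{hyp}), H\"{o}lder's inequality, and Lemma \ref{mom},
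\begin{equation}
\E\bigg[\mu\Big(\prod_{d=1}^{h}g_{j_{d},v_{d}}\Big)^{k/r}\bigg]\leq\E D^{k/r}\leq\prod_{i=1}^{r}\left(\E\|w_{i}\|_{p}^{k}\right)^{1/r}\leq e^{h(h+1)\ell}.\label{D}
\end{equation}

Our first goal is to show that $\alpha_{j}(v)$ is seldom much below $1$. Fix $j$ and choose $x$ with distribution $\pi$. The $r-1$ random functions $F_{ji}(\cdot,x_{i})$, $i\neq j$, are independent and have mean $1$ under $\nu=\mu_{j}$. Lemma \ref{mom} with $h=2|I|$, together with $\|\cdot\|_{1}\leq\|\cdot\|_{p}$, shows that they satisfy the hypotheses of Lemma \ref{conc} with $q=r-1$, $\kappa=k$, and $b=6\ell$. Therefore the function
\[
P(x)=\mu_{j}\Big(\prod_{i\neq j}F_{ji}(\cdot,x_{i})\Big)
\]
satisfies $\pi(|P-1|^{2\ell})^{1/(2\ell)}\leq30r^{2}\eta$. Changing the order of summation and using (\ref{chg}), we find that
\[
\mu_{j}(\alpha_{j})=\mu(P)\geq1-30er^{2}\eta\geq1-82r^{2}\eta.
\]
On the other hand, Jensen's inequality and (\ref{D}) with $h=1$ give
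\[
\mu_{j}(\max\{\alpha_{j},1\})\leq\left(1+e^{2\ell}\right)^{r/k}\leq e^{3r\eta}\leq1+4r\eta.
\]
Subtracting, we get $\mu_{j}((1-\alpha_{j})_{+})\leq84r^{2}\eta$. By Markov's inequality, the set
\[
B_{j}=\{v\in X_{j}:\alpha_{j}(v)\geq1-168r^{3}\eta\}
\]
has $\mu_{j}(B_{j})\geq1-1/(2r)$. Hence $B=B_{1}\times\cdots\times B_{r}$ has $\mu(B)\geq1/2$. Since $1-y\geq e^{-y/(1-y)}$ for $0\leq y<1$, we also have
\begin{equation}
\alpha_{j}(v)\geq e^{-170r^{3}\eta}\qquad\text{for all }v\in B_{j}.\label{al}
\end{equation}

Now we pass from single vertices to whole $r$-tuples. For $z\in X$, let
\[
R(z)=\mu\Big(\prod_{j=1}^{r}g_{j,z_{j}}\Big),
\]
and let $D(z)$ be the value of $D$ for $h=r$, $j_{d}=d$, and $v_{d}=z_{d}$. Choose $z$ with distribution $\pi$ conditioned on $B$. The $r$ random functions $g_{j,z_{j}}/\alpha_{j}(z_{j})$ are independent and have mean $1$ under $\nu=\mu$. To bound the corresponding moments $\E Y_{I}^{k/r}$, use (\ref{D}) with $h=2|I|$. For each of the $2|I|$ vertices, the conditioning costs a factor of at most $2$, and by (\ref{al}) the normalization costs a factor of at most $e^{170r^{2}\ell}$. Thus,
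\[
\E Y_{I}^{k/r}\leq\left(2e^{170r^{2}\ell}\right)^{2|I|}e^{6|I|^{2}\ell}\leq e^{350r^{2}\ell|I|^{2}}.
\]
As $k/r\geq1400r^{4}\ell$, Lemma \ref{conc} applies with $q=r$, $\kappa=k/r$, and $b=350r^{2}\ell$. It gives
\[
\bigg\|\frac{R(z)}{\prod_{j}\alpha_{j}(z_{j})}-1\bigg\|_{2\ell}\leq1750r^{5}\eta.
\]
Consider the sets
\begin{align*}
U_{1}&=\Big\{z\in B:R(z)<(1-10500r^{5}\eta)\prod\nolimits_{j}\alpha_{j}(z_{j})\Big\},\\
U_{2}&=\Big\{z\in X:D(z)>e^{3r^{3}\eta}\Big\}.
\end{align*}
Markov's inequality gives $\pi(U_{1})\leq6^{-2\ell}$ and, in view of (\ref{D}), $\pi(U_{2})\leq e^{r(r+1)\ell-3r^{2}\ell}\leq e^{-6\ell}$. By (\ref{chg}) and $\ell\geq2$,
\[
\mu(U_{1})+\mu(U_{2})\leq(e/6)^{\ell}+e^{-2\ell}<1/2\leq\mu(B).
\]
So there is a $z\in B\setminus(U_{1}\cup U_{2})$ with $\mu(z)>0$; in particular, $z\in N$.

The product $\prod_{j}g_{j,z_{j}}(x)=\prod_{i\neq j}F_{ij}(x_{i},z_{j})$ vanishes whenever $x\in(N\cap X)\setminus N(z)$. Hence (\ref{fac}) and (\ref{hyp}), with $N'=N(z)$, imply that
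\[
\frac{\lambda(N(z))}{\lambda(N)}\geq\frac{R(z)}{D(z)}\geq(1-10500r^{5}\eta)\,e^{-170r^{4}\eta-3r^{3}\eta}.
\]
Since $10500r^{5}\eta<0.27$, the first factor on the right is at least $e^{-15000r^{5}\eta}$. The whole right side is therefore at least $e^{-A\eta}$, and the lemma follows on taking $k$th powers.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th2}]
Set
\[
L=\ln(1/c),\qquad\ell=\lceil2L\rceil,\qquad k=6As.
\]
From $L\geq\ln r!\geq(r-1)\ln2$ we get $r\leq\ell\leq3L$. From $\eps\ln n/(CL)\geq L>1/2$ we get $L\leq s\leq2\eps\ln n/(CL)$. Thus $k$ is a multiple of $r$ and $k\geq2A\ell$. Moreover, as $\ln n\geq C\ln^{2}2$,
\begin{equation}
c^{2k}=e^{-12AsL}\geq n^{-24A\eps/C}>n^{-\eps/2}\geq2r/n.\label{size}
\end{equation}

We construct sets $N=N_{0}\supset N_{1}\supset\cdots\supset N_{s}$ and tuples $z^{h}\in N_{h-1}$, $h\in[s]$, so that
\begin{equation}
\lambda(N_{h})^{k}\geq c^{k}e^{-2A\ell h}.\label{inv}
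\end{equation}
Note that the right side is at least $c^{2k}$ for $h\leq s$, because $2A\ell s\leq kL$. For $h=0$, inequality (\ref{inv}) holds by Lemma \ref{basic}.

Suppose that $1\leq h\leq s$ and $N_{h-1}$ has been constructed. Then $\lambda(N_{h-1})\geq c^{2}\geq e^{-\ell}$, so Lemma \ref{step} provides $z^{h}\in N_{h-1}$ with
\[
\lambda(N_{h-1}(z^{h}))^{k}\geq c^{k}e^{-A\ell(2h-1)}\geq c^{2k}\geq2r/n.
\]
Let
\[
N_{h}=\{x\in N_{h-1}(z^{h}):x_{i}\neq z_{i}^{h}\text{ for all }i\in[r]\}.
\]
Applying Lemma \ref{basic} $r$ times, we see that
\[
\lambda(N_{h})^{k}\geq\lambda(N_{h-1}(z^{h}))^{k}-r/n\geq\tfrac{1}{2}\lambda(N_{h-1}(z^{h}))^{k}\geq c^{k}e^{-2A\ell h},
\]
as required.

Now set
\[
S_{i}=\{z_{i}^{1},\ldots,z_{i}^{s}\}\quad(i<r),\qquad S_{r}=\{z_{r}^{1},\ldots,z_{r}^{s}\}\cup\{x_{r}:x\in N_{s}\}.
\]
Any two of $z^{1},\ldots,z^{s}$ differ in every coordinate. This gives (b), and also $|S_{i}|=s$ for $i<r$. By Lemma \ref{basic}, (\ref{size}), and (\ref{inv}), we have $|N_{s}|\geq c^{2k}n^{r}>n^{r-\eps}$, and so $|S_{r}|>n^{1-\eps}$.

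It remains to check (a). If $u$ and $v$ come from the same tuple $z^{h}$, take $y=z^{h}$. Otherwise one of them comes from some $z^{h}$, and the other from a tuple $x$ which is either a later $z^{h'}$ or a member of $N_{s}$. In both cases $x\in N_{h}\subset N_{h-1}(z^{h})$, and the definition of $N_{h-1}(z^{h})$ supplies $y$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th1}]
Order the vertices of each member of $M$ arbitrarily, and apply Theorem \ref{th2} to the resulting set of $r$-tuples. No tuple repeats a vertex, so by (a) the sets $S_{1},\ldots,S_{r}$ are disjoint, and any two vertices from different sets form an edge of a member of $M$. We obtain a $K_{r}(s,\ldots,s,t)$ with $t=|S_{r}|>n^{1-\eps}$. By (b), $t\geq s$ and this subgraph contains $s$ disjoint members of $M$. Hence $M$ covers it.
\end{proof}

\subsubsection*{Concluding remarks}

Two questions are left open. First, for triangle-free $H$ the bound $\Omega_{H}(\ln n/\ln(1/c))$ of \cite{GHW25} needs no relation between $c$ and $n$, and it is conjectured there for all $H$ in the same generality. We have proved it for $c\geq\exp(-\sqrt{(\ln n)/C})$. Our argument does not reach smaller $c$, because Lemma \ref{step} requires $k\geq2A\ell$. Second, we have not optimized $C$, and we do not know whether it can be replaced by a constant independent of $r$.

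\begin{thebibliography}{99}

\bibitem{FHHK23}Y. Filmus, H. Hatami, K. Hosseini, E. Kelman, Sparse graph counting and Kelley--Meka bounds for binary systems, arXiv:2311.12248.

\bibitem{FLW21}J. Fox, S. Luo, Y. Wigderson, Extremal and Ramsey results on graph blowups, \emph{J. Comb.} \textbf{12} (2021), 1--15.

\bibitem{FWZ26}J. Fox, Y. Wigderson, Y. Zhou, Finding blowups one vertex at a time, arXiv:2605.23301.

\bibitem{GHW25}A. Gir\~{a}o, Z. Hunter, Y. Wigderson, Blowups of triangle-free graphs, \emph{Advances in Combinatorics} 2025:10, arXiv:2408.12913.

\bibitem{KLM14}P. Keevash, J. Lenz, D. Mubayi, Spectral extremal problems for hypergraphs, \emph{SIAM J. Discrete Math.} \textbf{28} (2014), 1838--1854.

\bibitem{KLM23}Z. Kelley, S. Lovett, R. Meka, Explicit separations between randomized and deterministic Number-on-Forehead communication, arXiv:2308.12451.

\bibitem{KeMe23}Z. Kelley, R. Meka, Strong bounds for 3-progressions, arXiv:2302.05537.

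\bibitem{Mub26}D. Mubayi, Large blow-ups of uniform hypergraphs, arXiv:2611.33108.

\bibitem{Nik08}V. Nikiforov, Graphs with many $r$-cliques have large complete $r$-partite subgraphs, \emph{Bull. London Math. Soc.} \textbf{40} (2008), 23--25.

\bibitem{Nik08a}V. Nikiforov, Graphs with many copies of a given subgraph, \emph{Electron. J. Combin.} \textbf{15} (2008), Note 6.

\bibitem{RoSc12}V. R\"{o}dl, M. Schacht, Complete partite subgraphs in dense hypergraphs, \emph{Random Structures Algorithms} \textbf{41} (2012), 557--573.

\end{thebibliography}

\end{document}
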